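\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\hh}{\widehat{\mathfrak{h}}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}
\title{On Macdonald Positivity for Arbitrary Root Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
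\maketitle

\begin{abstract}
We prove a positivity theorem for Macdonald polynomials of any Lie type, with both parameters free: once normalized, they are the bigraded characters of spaces of sections of line bundles on the arc space of the Grothendieck--Springer resolution. The resulting $q,t$-Kostka coefficients specialize both to the energy sums of the quantum alcove model and to Lusztig's analogues of weight multiplicities.
\end{abstract}

\section{Introduction}

The {\em Macdonald polynomials} $P_\lambda(q,t)$ are Weyl group invariant orthogonal polynomials which deform the irreducible characters $\chi_\lambda$ of a simple Lie algebra \cite{mac}. Two of their specializations have well-known positivity properties. At $t=0$, they are the characters of tensor products of single-column {\em Kirillov--Reshetikhin (KR) crystals}, graded by the energy function \cite{lnsss}. The {\em quantum alcove model} \cite{ll} computes this grading in all types, and Lenart and Schultze \cite{ls} completed its translation into the language of tableaux in the classical types. At $q=0$, they are Hall--Littlewood polynomials, whose transition coefficients are Lusztig's {\em $t$-analogues of weight multiplicities} \cite{lus}.

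In type $A$, both families are computed by the charge statistic. Both are also specializations of the {\em $q,t$-Kostka polynomials}, whose positivity was conjectured by Macdonald and proved by Haiman \cite{hai}. In the other types the two families differ. For classical root systems they were recently related by dualities which change the root system \cite{ckl,gill}. However, we know of no positivity theorem, beyond type $A$, that keeps both parameters. Our goal is to prove one for all root systems.

Let $(x;q)_\infty:=\prod_{k\ge0}(1-xq^k)$. For a dominant weight $\lambda$, we put
\begin{equation}\label{defH}
H_\lambda(q,t):=\prod_{\alpha\in\Phi^+}\frac{(q^{\pr{\lambda}{\alpha^\vee}}t^{\pr{\rho}{\alpha^\vee}+1};q)_\infty}{(q^{\pr{\lambda}{\alpha^\vee}}t^{\pr{\rho}{\alpha^\vee}};q)_\infty}\cdot\frac{P_\lambda(q,t)}{\prod_{\alpha\in\Phi}(te^\alpha;q)_\infty}=\sum_\nu K_{\nu\lambda}(q,t)\,\chi_\nu\,.
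\end{equation}
The first product plays the role of Macdonald's hook product, and the last one replaces the plethystic substitution. We show that every $K_{\nu\lambda}(q,t)$ has nonnegative integer coefficients, by proving a Borel--Weil theorem for $H_\lambda$ (Theorem~\ref{main}). These coefficients are power series in $q$. In type $A$ they are not the $q,t$-Kostka polynomials themselves, and we do not reprove Haiman's theorem.

The closest earlier results are the following. The geometric statement is due to Brylinski and Broer at $q=0$ \cite{bry,bro}, and at $t=0$ it corresponds to the Borel--Weil theorem for Weyl modules, cf.\ \cite{bf}. For general $q,t$, Macdonald polynomials were interpreted through Euler characteristics in \cite{bfs,kho}, which does not yield positivity. A normalization like \eqref{defH} occurs in the superconformal index \cite{grry}.

Our proof attaches a module to every alcove, and an exact sequence to every step of an alcove path. Freeness of these modules then propagates backwards, from the far end of the path. We use the flop functors of Bezrukavnikov and Riche \cite{br}, and rings modeled on the opers of Frenkel and Gaitsgory \cite{fg}. The modules were suggested by the wall-crossing of Hodge filtrations studied by Davis and Vilonen \cite{dv}, although no Hodge theory is needed.

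\section{Background}

\subsection{Root systems}
Let $G$ be a simply connected complex simple group of rank $r$, with maximal torus $T$ and Lie algebras $\g\supset\h$. We use the standard notation $\Phi\supset\Phi^+$, $\alpha_1,\ldots,\alpha_r$, $\theta$, $\rho$, $W$, $\Lambda$ for the roots, simple roots, highest root, half sum of the positive roots, Weyl group, and weight lattice. The roots of the Borel subgroup $B\supset T$ are the {\em negative} ones, and $\mathfrak b=\h\oplus\mathfrak n$ is its Lie algebra. The hyperplanes $H_{\alpha,m}:=\{x\in\h^*_{\mathbb R}:\pr{x}{\alpha^\vee}=m\}$ cut out the {\em alcoves}, and $A_\circ$ is the fundamental one.

Let $\widehat\Phi^+$ be the set of positive real affine roots $\beta=\alpha+k\delta$, and $\alpha_0:=\delta-\theta$. Let $\widehat Q^+:=\sum_{i=0}^r\Z_{\ge0}\alpha_i$ and $q:=e^\delta$. The reflection $s_\beta$ acts on $\Lambda\oplus\Z\delta$ by $\mu\mapsto\mu-\pr{\mu}{\alpha^\vee}\beta$. A {\em point of level $\kappa$} is a pair $\xi=(\bar\xi,\kappa)\in\h^*_{\mathbb R}\times\mathbb R$, and we set
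\[\pr{\xi}{\beta^\vee}:=\pr{\bar\xi}{\alpha^\vee}+\frac{2k\kappa}{\pr\alpha\alpha}\,,\qquad s_\beta\xi:=(\bar\xi-\pr{\xi}{\beta^\vee}\alpha,\,\kappa)\,.\]
If $\kappa>0$, the number $\ell(\xi)$ of $\beta\in\widehat\Phi^+$ with $\pr{\xi}{\beta^\vee}<0$ is finite. We call $\xi$ {\em generic} (resp.\ {\em subgeneric}) if $\pr{\xi}{\beta^\vee}\in\Z$ for no (resp.\ exactly one) $\beta\in\widehat\Phi^+$.

\subsection{Macdonald polynomials}
Let $\Pi(\mu)$ be the set of weights of the irreducible $G$-module with extremal weight $\mu$. The polynomial $P_\lambda(q,t)$ is $W$-invariant, is supported on $\Pi(\lambda)$, and has leading term $e^\lambda$. These polynomials are orthogonal for the weight function $\prod_{\alpha\in\Phi}(e^\alpha;q)_\infty/(te^\alpha;q)_\infty$. The {\em Demazure--Lusztig operators} are
\[\mathsf T_i:=t\,s_i+(1-t)\,\frac{1-s_i}{e^{\alpha_i}-1}\qquad(0\le i\le r)\,.\]
For a dominant $\gamma$ in the coroot lattice, let $\mathsf Y_\gamma$ be their product along a reduced word of the translation by $\gamma$.

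\begin{theorem}{\rm \cite{che}, \cite[Chapter 5]{mac}}\label{cher}
The span of $\{e^\mu:\mu\in\Pi(\lambda)\}$ has a basis of nonsymmetric Macdonald polynomials $E_\mu=e^\mu+\cdots$, where $\mu\in\Pi(\lambda)$. The operator $\mathsf Y_\gamma$ multiplies $E_\mu$ by $q^{-\pr\mu\gamma}$ times a power of $t$. The symmetrizer $f\mapsto\sum_{w\in W}w\big(f\prod_{\alpha\in\Phi^+}\frac{1-te^{-\alpha}}{1-e^{-\alpha}}\big)$ maps $E_\lambda$ to a multiple of $P_\lambda$.
\end{theorem}

\subsection{The flop functors}\label{flops}
Let $\I$ be the preimage of $B$ in $G[[z]]$, extended by loop rotation, where $z$ has weight $-\delta$. We write $\I=\widehat T\ltimes U$ with $U$ prounipotent, and denote the Lie algebras of $\I$ and $\widehat T$ by $\ii$ and $\hh$. Let $S:=\C[\hh]$ and $R:=\C[\ii]$. So $R$ is a polynomial ring over $S$ with weights in $\widehat Q^+$, and the affine roots are linear forms in $S$. We will often use the fact that a graded map between polynomial rings, with finitely many variables in each positive degree, is invertible if its linear part is.

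A {\em module} is an $\I$-equivariant graded $R$-module. Characters record the degree by $t$, and $t^de^\mu M$ denotes a shift of degree and weight. We say that $M$ is {\em $S$-free} if all its weight spaces are free of finite rank over $S$. We write $M/\beta$ for $M/\beta M$.

Fix $i\in\{0,\ldots,r\}$, and let $\mathcal P_i\supset\I$ be the minimal parahoric subgroup. Modules are the same as equivariant quasicoherent sheaves on $\widetilde{\mathfrak p}_i:=\mathcal P_i\times^{\I}\ii$. This is the product of an affine space with the Grothendieck resolution of $\mathfrak{sl}_2$, which is the total space of $\OO_{\PP^1}(-1)^2$. Let $x_i\in R$ be the coordinate of weight $\alpha_i$, and let $Y_i=\{\alpha_i=x_i=0\}\subset\widetilde{\mathfrak p}_i$ be the zero section.

Passing to the other eigenline defines a birational involution $\sigma_i$ of $\widetilde{\mathfrak p}_i$, the {\em Atiyah flop}. It is regular where $\alpha_i\ne0$, and acts on $S$ by $s_i$. Both projections $p_1,p_2$ from the closure $X_i$ of its graph are the blow-up of $Y_i$. Up to the affine factor, $X_i$ is the total space of $\OO(-1,-1)$ on $\PP^1\times\PP^1$. The divisor of $\alpha_i$ on it is $D+E$, where $D$ lies over the diagonal and $E$ is exceptional. For $m\in\Z$, we define a functor on the derived category of modules by
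\[\T_{i,m}M:=Rp_{1*}\big(Lp_2^*M\otimes\OO(mD)\big)\,.\]
It commutes with filtered colimits, and agrees with $\sigma_i^*$ where $\alpha_i\neq0$.

\begin{proposition}\label{T}
\begin{enumerate}
\item[{\rm(a)}] There is a natural triangle $\T_{i,m-1}M\to\T_{i,m}M\to e^{m\alpha_i}M\otimes^L_SS/\alpha_i$.
\item[{\rm(b)}] $\T_{i,m}(e^\mu M)\cong e^{s_i\mu}\,\T_{i,m+\pr{\mu}{\alpha_i^\vee}}M$.
\item[{\rm(c)}] $\T_{i,-m-1}\T_{i,m}M\cong tM$, naturally in $M$.
\item[{\rm(d)}] $\T_{i,m}R=\sum_{k=0}^m(x_i/\alpha_i)^kR$ for $m\ge0$.
\item[{\rm(e)}] $\T_{i,-m-1}$ takes a sheaf $\OO_{\PP^1}(m)\boxtimes V$ on $Y_i$ to a complex concentrated in degree $-1$.
\item[{\rm(f)}] $R\Gamma(\widetilde{\mathfrak p}_i,\T_{i,0}M)\cong R\Gamma(\widetilde{\mathfrak p}_i,M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both projections identify $D$ with $\{\alpha_i=0\}$, and $\OO(D)|_D$ has weight $\alpha_i$; this gives (a). Part (b) is an identity of line bundles on $\PP^1\times\PP^1$. It reduces (c) to the invertibility of the flop functor $\T_{i,0}$ \cite{bo,br}, whose adjoint has kernel $\OO(E)\cong t^{-1}\OO(-D)$. Part (d) follows from $\OO(mD)=\alpha_i^{-m}\OO(-mE)$. The derived pullback of $\OO_{\PP^1}(m)$ has cohomology $\OO_E(0,m)$ in degree $0$ and $\OO_E(-1,m+1)$ in degree $-1$, which gives (e). Finally, (f) follows from $Rp_{2*}\OO=\OO$.
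\end{proof}

Consider complexes built from the modules $t^de^\mu R$ by finitely many shifts and cones. By (a), (b), (d), the functor $\T_{i,-1}$ acts on their normalized characters $\ch(\cdot)/\ch R$ as $\mathsf T_i$.

\section{The main theorem}

The Grothendieck--Springer resolution has the arc space
\[\widetilde\g[[z]]:=G[[z]]\times^{B[[z]]}\mathfrak b[[z]]\,.\]
It maps to $\h[[z]]$ and to $G/B$. Let $Z_\infty$ be the polynomial ring of functions on $\h[[z]]$, and let $\mathcal L_\lambda$ be the pullback of the line bundle $G\times^B\C_\lambda$. Sections of $\mathcal L_\lambda$ are bigraded by loop rotation ($q$) and by dilation of $\mathfrak b[[z]]$ ($t$).

\begin{theorem}\label{main}
For every dominant $\lambda$, the $Z_\infty$-module $H^0(\widetilde\g[[z]],\mathcal L_\lambda)$ is free, and its fiber at $0$ is a bigraded $G$-module with character $H_\lambda(q,t)$. In particular,
\[K_{\nu\lambda}(q,t)\in\Z_{\ge0}[t][[q]]\qquad\mbox{for all dominant $\nu,\lambda$}\,.\]
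\end{theorem}

We have $H_\lambda(q,0)=P_\lambda(q,0)$, so $K_{\nu\lambda}(q,0)$ is the energy sum over the classically highest vertices of weight $\nu$ in the quantum alcove model \cite{lnsss}. At the other extreme, $K_{\nu\lambda}(0,t)$ is Lusztig's $t$-analogue of the multiplicity of $\lambda$ in $\chi_\nu$ \cite{bry}. Moreover, $H_\lambda(q,q)$ is the character of the simple module of highest weight $\lambda$ at the critical level \cite{ara,fg}.

\begin{example}{\rm
In type $D_4$ we have $P_\theta=\chi_\theta+(q-t)(1+t^2)^2/(1-qt^5)$. The coefficient of $q$ in $K_{\theta\theta}$ receives negative contributions from both the first factor of \eqref{defH} and $P_\theta$. They add up to $t-2t^2+2t^3-4t^4-t^6$, once $1/(t;q)^4_\infty$ is moved from the first factor to the last one. The total is $2t+3t^2+5t^3+t^4+t^5$.
}\end{example}

\section{The lattices at positive level}\label{poslevel}

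The map $U\times\hh\to\ii$, $(u,a)\mapsto\mathrm{Ad}(u)a$, embeds $R$ into $\widetilde R:=\C[U]\otimes S$. It becomes an isomorphism when all affine roots are inverted. Localize instead at the prime $(\beta)\subset S$, for $\beta\in\widehat\Phi^+$. Then every element of $\ii$ can be conjugated into the sum of $\hh$ and the root space of $-\beta$. Hence $\widetilde R_{(\beta)}=R_{(\beta)}[u_\beta]$, where $\beta u_\beta$ is one of a set of polynomial generators of $R_{(\beta)}$ over $S_{(\beta)}$, and has weight $\beta$.

\begin{definition}
Given $m_\beta\in\Z_{\ge0}\cup\{\infty\}$ for $\beta\in\widehat\Phi^+$, the {\em lattice} with exponents $m_\beta$ is the intersection of the following modules, indexed by the height one primes $\mathfrak q$ of $S$:
\[\textstyle\sum_{k\le m_\beta}u_\beta^k\,R_{(\beta)}\quad\mbox{if $\mathfrak q=(\beta)$}\,,\qquad\qquad R_{\mathfrak q}\quad\mbox{otherwise}\,.\]
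For a point $\xi$, let $M(\xi)$ be the lattice with exponents $\max(0,\lfloor-\pr{\xi}{\beta^\vee}\rfloor)$.
\end{definition}

For finite $m_\beta$, the first module equals $\beta^{-m_\beta}(R_{(\beta)}\cap\beta\widetilde R_{(\beta)})^{m_\beta}$, so lattices are $\I$-stable. Away from $\alpha_i=0$ the flop $\sigma_i$ preserves $R$ and $\widetilde R$, since it lifts to $\mathcal P_i/\widehat T\times\hh$. Therefore it carries the local module at $\beta\neq\alpha_i$ to the one at $s_i\beta$ with the same exponent. The weight spaces of a lattice are reflexive $S$-modules. We also note that
\begin{equation}\label{trunc}
\mbox{in weight $\mu$, the term $u_\beta^kR_{(\beta)}$ vanishes unless $\mu-k\beta\in\widehat Q^+$.}
\end{equation}

Let $\Theta\subset\widehat\Phi^+$ be the set of roots which are negative on some point of level $\ge0$. Let $U_\Theta\subset U$ be the subgroup with roots $-\Theta$, and let $\ii_\Theta\subset\ii$ be the complementary subalgebra. Then
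\begin{equation}\label{infty}
\mbox{$\C[U_\Theta\times\ii_\Theta]$ is the lattice with exponents $\infty$ on $\Theta$ and $0$ elsewhere.}
\end{equation}
Indeed, this ring is $S$-free. It localizes to $\widetilde R_{(\beta)}$ for $\beta\in\Theta$, and to $R_{\mathfrak q}$ at the other height one primes.

\begin{theorem}\label{one}
Let $\xi$ have positive level.
\begin{enumerate}
\item[{\rm(a)}] $M(\xi)$ is $S$-free.
\item[{\rm(b)}] Let $b=\pr{\xi}{\alpha_i^\vee}$. If $b>0$, then $\T_{i,\lfloor b\rfloor}M(\xi)=M(s_i\xi)$. If $b<0$ and $b\notin\Z$, then $\T_{i,\lfloor b\rfloor}M(\xi)\cong tM(s_i\xi)$.
\item[{\rm(c)}] Let $\xi$ be subgeneric, with $\pr{\xi}{\beta^\vee}=-m\in\Z_{<0}$. Let $M^-(\xi)\subset M(\xi)$ be obtained by lowering the exponent of $\beta$ by one. Then
\[M(\xi)/M^-(\xi)\cong t^de^{m\beta}M(s_\beta\xi)/\beta\,,\qquad\mbox{where }2d+1=\ell(\xi)-\ell(s_\beta\xi)\,.\]
\end{enumerate}
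\end{theorem}

\begin{proof}
Assume that no root vanishes on $\xi$, and let $n=\ell(\xi)$. Choose $i_1,\ldots,i_n$ such that $\xi_k:=s_{i_k}\cdots s_{i_1}\xi$ has length $n-k$. The roots negative on $\xi$ are $\gamma_k:=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. Put $b_k:=-\pr{\xi}{\gamma_k^\vee}=\pr{\xi_k}{\alpha_{i_k}^\vee}$, and
\[K(\xi):=\T_{i_1,\lfloor b_1\rfloor}\cdots\T_{i_n,\lfloor b_n\rfloor}R\,.\]
We prove by induction on $n$ that $K(\xi)=M(\xi)$, and that this module is $S$-free. Replacing $\xi$ by a generic point near $(1+\epsilon)\xi$ changes none of the integers in (a) and (b). So the claim implies (a) and, with Proposition~\ref{T}(c), also (b). In particular, we may use (b) for pairs of points of length less than $n$.

{\em Crossing one wall.} Let $\xi$ be as in (c), with $\beta=\gamma_k$. Let $K^-(\xi)$ be obtained by lowering the $k$-th index. By Proposition~\ref{T}(a), the cone of $K^-(\xi)\to K(\xi)$ is
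\[\T_{i_1,\lfloor b_1\rfloor}\cdots\T_{i_{k-1},\lfloor b_{k-1}\rfloor}\big(e^{m\alpha_{i_k}}M(\xi_k)/\alpha_{i_k}\big)\,.\]
Move the weight shift to the left using Proposition~\ref{T}(b). It becomes $e^{m\beta}$, and the $j$-th index becomes $\lfloor\pr{\xi_j'}{\alpha_{i_j}^\vee}\rfloor$, where $\xi'_j:=s_{i_{j+1}}\cdots s_{i_{k-1}}\xi_k$. These pairings are not integers, and all $\xi_j'$ have length less than $n$. Hence (b) applies $k-1$ times, and the cone is $t^de^{m\beta}M(\xi_0')/\beta$. Here $\xi_0'=s_\beta\xi$, and $d$ counts the steps that decrease the length. So $\ell(s_\beta\xi)=n-1-2d$. By induction, the cone is a module whose weight spaces have projective dimension at most $1$ over $S$.

{\em Moving along a ray.} After a small perturbation, we may assume that each $c\xi$, for $c>0$, is generic or subgeneric. For small $c$ we have $K(c\xi)=R$. By the previous step, the $K(c\xi)$ form an increasing family of modules. In each weight, this family stabilizes.

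Its union is $\T_{i_1,\infty}\cdots\T_{i_n,\infty}R$, where $\T_{i,\infty}$ is defined by the correspondence $X_i\setminus D$. This functor restricts to $x_i=0$, twists by $s_i$, and induces from $\I\cap s_i\I s_i$ to $\I$. If $\alpha_i\notin\Theta$, then $x_i$ is a coordinate on $U_\Theta\times\ii_\Theta$. So $\T_{i,\infty}$ takes the ring \eqref{infty} for $\Theta$ to the one for $\{\alpha_i\}\cup s_i\Theta$. Hence the union is the ring \eqref{infty} for $\{\gamma_1,\ldots,\gamma_n\}$, which is $S$-free.

Thus each weight space of $K(\xi)$ is a submodule of a free module, with a quotient of projective dimension at most $1$. It is therefore projective, and so free, being graded.

{\em Identifying the lattice.} At the prime $(\gamma_k)$, all the functors but the $k$-th are pullbacks along flops which are regular there. So Proposition~\ref{T}(d) shows that $K(\xi)$ and $M(\xi)$ have the same localization. At the other height one primes both localize to $R$. Since both are reflexive, they are equal. Now (c) follows from the first step.
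\end{proof}

\section{The lattices of alcoves}\label{alcoves}

For an alcove $A$, let $M(A):=M(\bar\xi,0)$, where $\bar\xi\in A$. By \eqref{trunc}, in any given weight it agrees with $M(\bar\xi,\kappa)$ for small $\kappa>0$, so it is $S$-free. We put
\[\bar S:=S/\delta=\C[\h]\,,\qquad\bar R:=R/\delta\,,\qquad F(A):=M(A)/\delta\;\subset\;\bar R[\Phi^{-1}]\,.\]
Note that $F(wA_\circ)=\bar R$ for $w\in W$.

An element of $\ii$ with $\delta=0$ and with regular component in $\h$ is $U$-conjugate to a unique $a(z)\in\h[[z]]$. This embeds $Z_\infty$ into the $U$-invariants of $\bar R[\Phi^{-1}]$. The flop $\sigma_i$ acts on $Z_\infty$ through the image of $s_i$ in $W$.

For a Weyl chamber $C$, let $F(C)$ be the union of the $F(A)$ with $A\subset C$. By \eqref{infty}, it equals $\C[U_\Theta\times\ii_\Theta]/\delta$, where $\Theta$ consists of the roots negative on $C\times\{0\}$. Hence
\begin{equation}\label{far}
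\mbox{$F(C)$ is a polynomial ring over $Z_\infty$.}
\end{equation}

\begin{definition}
A {\em step} $A\to A^+$ across $H_{\alpha,m}$, where $\alpha\in\Phi$ and $m\ge1$, is a pair of adjacent alcoves separated by this hyperplane, with $A$ on the side of the origin. Let $\beta_1,\ \beta_2=\beta_1+\delta,\ \ldots$ be the positive roots in $-\alpha+\Z\delta$. Let $M^k$ be obtained from $M(A)$ by raising the exponents of $\beta_1,\ldots,\beta_k$ from $m-1$ to $m$. We set $F^k:=M^k/\delta$ and $L:=F^0/\alpha F^1$.
\end{definition}

So $F^0=F(A)$ and $\bigcup_kF^k=F(A^+)$. Objects attached to the {\em reflected step} $s_\alpha A\to s_\alpha A^+$ are marked with a prime. A general ray from the origin passes through a sequence of steps.

\begin{proposition}\label{step}
Let $A\to A^+$ be a step. Choose $w\in W$ with $w^{-1}A$ dominant, and write $\alpha=w\gamma$ and $\beta_k=-\alpha+j_k\delta$. The modules $F^k$ are $\bar S$-free, and for $k\geq 1$ we have
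\[F^k/F^{k-1}\cong t^{d_k}e^{m\beta_k}F(s_\alpha A)/\alpha\,,\qquad 2d_k+1=\ell(w)-\ell(ws_\gamma)+2j_k\pr{\rho}{\gamma^\vee}\,.\]
\end{proposition}

\begin{proof}
Take a general point $\xi_0$ of level $0$ on the common facet, and a general point $\eta$ of positive level with $\pr{\eta}{\beta_k^\vee}=0$. Then $\xi=\xi_0+\epsilon\eta$ is subgeneric for all but countably many $\epsilon$. As $\epsilon\downarrow0$, the lattices $M(\xi)$, $M^-(\xi)$, $M(s_{\beta_k}\xi)$ increase to $M^k$, $M^{k-1}$, $M(s_\alpha A)$, and they stabilize in each weight.

After localization at $(\beta_k)$, both sides of Theorem~\ref{one}(c) become cyclic modules generated in weight $m\beta_k$, which do not depend on $\epsilon$. So the isomorphisms are compatible after rescaling. We pass to the limit, and reduce modulo $\delta$.

Finally, write $\bar\xi/\kappa=wx$, where $x$ lies deep in the dominant chamber. Then $\ell(\xi)=\ell(w)+\sum_{\beta\in\Phi^+}\lfloor\pr x\beta\rfloor$, and $s_{\beta_k}$ replaces $wx$ by $ws_\gamma(x-j_k\gamma^\vee)$. This gives $d_k$.
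\end{proof}

We have $j_1=1$ if $\alpha\in\Phi^+$, and $j_1=0$ otherwise. It follows that
\begin{equation}\label{shifts}
d_{k+1}-d_k=\pr{\rho}{\gamma^\vee}=d_1+d_1'+1\,.
\end{equation}
It also follows that $d_k=0$ precisely when $k=1$ and $ws_\gamma\to w$ is an edge of the quantum Bruhat graph. Thus Proposition~\ref{step} lifts to modules the folding recursion of Ram and Yip \cite{ry}. Its part of degree zero is the recursion behind the quantum alcove model, which was lifted to modules in \cite{fm}.

\section{The action of $Z_\infty$ in type $A_1$}\label{rankone}

Sections \ref{flops}, \ref{poslevel}, and \ref{alcoves} apply without change to a reductive group with derived group $SL_2$, which is the case considered here. Write $\{i,j\}=\{0,1\}$, $W=\{1,s\}$, and $\alpha_1(a(z))=\sum_kh_kz^k$. So $h:=h_0$ equals $\alpha_1=-\alpha_0$ in $\bar S$. Let $Z_n\subset Z_\infty$ be generated by $\bar S$, by $h_1,\ldots,h_n$, and by the coefficients of $p(a(z))$ for $p\in\bar S^W$. By Chevalley's theorem, $Z_0\subset\bar R$.

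Fix $m\ge1$, and let $n:=m-1$. There are two steps with this value of $m$. We give the subscript $i$ to the one with $\beta_1=\alpha_i$, and put $N_i:=F_i^0/h$. Passing to the limit in Theorem~\ref{one}(b) as above, we obtain
\begin{equation}\label{period}
\T_{i,n}M_j^0=M_i^0\,,\qquad\T_{i,m}M_j^k=M_i^{k+1}\,.
\end{equation}
The same relations hold for the $F_i^k$. So the equivalence $\Y:=\T_{i,n}\T_{j,n}$ preserves $N_i$.

\begin{lemma}\label{rigid}
Let $\psi$ be an endomorphism of $N_i$, up to a shift by $q^at^b$. If $\Y^{-l}(\psi)$ kills $1$ for all $l\ge0$, then $\psi=0$. If $\psi$ preserves weights, then it is the multiplication by an element of $\bar S/h$.
\end{lemma}

\begin{proof}
Let $\mathcal D_i(b,n)$ be the class of complexes built by shifts and cones from the modules $t^de^{b'\delta+p\alpha_i}R$ with $b'\ge b$ and $1\le p\le n$. We have
\[\T_{j,n}(e^{p\alpha_i}R)=e^{p\delta+p\alpha_j}\T_{j,n-2p}R\,.\]
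By Proposition~\ref{T}(a), the last complex is built from shifts in degree of the $e^{k\alpha_j}R$, where $0\le k\le n-2p$ or $n-2p<k\le0$. Hence $\T_{j,n}$ maps $\mathcal D_i(b,n)$ into $\mathcal D_j(b+1,n)$. Moreover, $(\T_{i,n}R)/R$ lies in $\mathcal D_i(0,n)$.

The lattice $M_i^0$ is a union of lattices $\T_{i,n_1}\T_{j,n_2}\cdots R$ with $n\ge n_1\ge n_2\ge\cdots\ge0$. So $M_i^0/R$ is a union of modules in $\mathcal D_i(0,n)$, and the cohomology of $\Y^l(M_i^0/R)$ has its weights in $2l\delta+\widehat Q^+$. Therefore, in any given weight, $H^0(\Y^lR)\to N_i$ is onto for large $l$.

If $\Y^{-l}(\psi)$ kills $1$, then $\psi$ kills the image of this map, which proves the first claim. If $\psi$ preserves weights, then $c_l:=\Y^{-l}(\psi)(1)$ lies in $\bar S/h$, and $\psi-c_l$ kills the same image. For large $l$ the image contains $1$, so $c_l=\psi(1)$.
\end{proof}

In the next statement we set $F_i^{-1}:=hF_i^0$.

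\begin{proposition}\label{A1}
\begin{enumerate}
\item[{\rm(a)}] $L_i$ is a sheaf of the form $\OO_{\PP^1}(n)\boxtimes V$ on $Y_i$.
\item[{\rm(b)}] For $k\ge0$, we have $Z_nF_i^k\subset F_i^k$ and $h_mF_i^k\subset F_i^{k+1}$. The induced map $h_m:F_i^k/F_i^{k-1}\to F_i^{k+1}/F_i^k$ is injective.
\item[{\rm(c)}] Every isomorphism $F_i^1/F_i^0\to e^{m\alpha_i}N_j$ is $s$-semilinear over $Z_n$, and maps the image of $h_mF^0_i$ onto $hF_j^1/hF_j^0$. This remains true after inverting a $W$-stable set of homogeneous elements of $\bar S$ prime to $h$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{period} and the sequence $0\to\OO(mD)\xrightarrow{h}\OO(nD)\to\OO_E(n,n)\to0$, we have $L_i=Rp_{1*}(Lp_2^*F_j^0\otimes\OO_E(n,n))$. This gives (a).

We prove the rest by induction on $m$. We have $Z_nF_i^0\subset F_i^0$: this is clear for $m=1$, and otherwise follows from (b) for $m-1$. The functors turn multiplication by $g$ into multiplication by $s(g)$. So \eqref{period} shows that $Z_n$ preserves every $F_i^k$. The element $v:=hh_m$ is $s$-invariant. It lies in $Z_n$, as one sees from the coefficient of $z^m$ in $\alpha_1(a(z))^2$.

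By Proposition~\ref{T}(a) and \eqref{period}, we have an isomorphism $F_i^1/F_i^0\cong e^{m\alpha_i}N_j$. It is $s$-semilinear over $Z_n$ by naturality. Multiplication by $h$ then gives an exact sequence
\[0\to te^{m\alpha_i}N_j\xrightarrow{\ \iota_i\ }N_i\to L_i\to0\,.\]
Let $\phi_i:=\iota_i\iota_j$, an injective endomorphism of $N_i$ up to the shift $q^mt^2$. We claim that
\begin{equation}\label{key}
\mbox{$v$ acts on $N_i$ as a nonzero constant multiple of $\phi_i$.}
\end{equation}

First we check this on the element $1$. View $h_m$ as a coordinate in the ring \eqref{infty}, for $\Theta=\alpha_i+\Z_{\ge0}\delta$. By \eqref{trunc}, this ring agrees with $M_i^1$ in weight $m\delta$, so $h_m\in M_i^1$.

Choose root vectors $f,f'$ for $-\alpha_i,-\alpha_j$ with $[f,[f,f']]=-2zf$. Let $a\in\hh$ and $u=\sum_{k\ge0}u_kz^k$. The element $\mathrm{Ad}(\exp uf)(a+f+f')$ lies in $\ii_\Theta$ if and only if
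\[\alpha_iu_0=-1\,,\qquad(\alpha_i+k\delta)u_k=\sum_{b+c=k-1}u_bu_c\quad(k\ge1)\,.\]
In that case $h_m=\pm2u_{m-1}$. By induction, the leading term of $u_k$ along $\alpha_i=0$ is $\delta^{-k}u_0^{k+1}$. Thus $h_m$ has a pole of order $m$, and $h_m\notin M_i^0$.

In weight $m\alpha_j$, the lattice $M_j^0$ is generated by $x_j^m/\alpha_j^{n}$, which has degree $1$ and reduces to $\pm\iota_j(1)$. Since $h_m$ also has degree $1$, its image in $M_i^1/M_i^0\cong e^{m\alpha_i}M_j^0/\alpha_i$ is a nonzero constant multiple of this generator. So $v\cdot1=c\,\phi_i(1)$ in $N_i$, with $c\in\C^\times$.

Next we show that $\T_{i,n}(\phi_j)=\phi_i$. For a module $N$ killed by $h$, the connecting map of Proposition~\ref{T}(a) is a natural map $te^{m\alpha_i}N\to H^0(\T_{i,n}N)$. For $N=N_j$ it equals $\pm\iota_i$. By naturality,
\[\T_{i,n}(\phi_j)\,\iota_i=\iota_i\,\phi_j=\phi_i\,\iota_i\,.\]
So $\T_{i,n}(\phi_j)-\phi_i$ factors through a map $L_i\to N_i$. The equivalence $\T_{i,-n-1}$ takes $N_i$ to a module, and takes $L_i$ to a complex in degree $-1$ by Proposition~\ref{T}(e). Hence this map is zero.

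It follows that $v-c\phi_i$ is fixed by $\Y$ and kills $1$. Lemma~\ref{rigid} now gives \eqref{key}.

By \eqref{key}, we have $vF_i^0\subset hF_i^1$, that is, $h_mF_i^0\subset F_i^1$. The induced map $N_i\to F_i^1/F_i^0$ is $c\,\iota_j$. This proves (c) for our isomorphism. By Lemma~\ref{rigid}, whose proof is compatible with localization, any other isomorphism differs from it by a scalar.

Finally, \eqref{period} gives $h_mF_i^k\subset F_i^{k+1}$ for all $k$. By \eqref{period} and Proposition~\ref{T}(b),(c), the module $F_i^k/F_i^{k-1}$ is a shift of $N_j$ for $k\ge1$, compatibly with $v$. Since $v=hh_m$ is injective on $N_j$ by \eqref{key}, so is $h_m$.
\end{proof}

\section{The action of $Z_\infty$ in arbitrary type}

\subsection{The ring of an alcove}
For an alcove $A$ and $\alpha\in\Phi$, let $n_\alpha:=\lceil|\pr{\bar\xi}{\alpha^\vee}|\rceil\ge1$, where $\bar\xi\in A$.

\begin{proposition}\label{rings}
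There are bigraded subrings $Z(A)\subset Z_\infty$, polynomial over $\bar S$, with $Z(wA)=wZ(A)$ for $w\in W$, and with the following properties.
\begin{enumerate}
\item[{\rm(a)}] $Z(A)$ agrees with $Z_\infty$ after inverting $\Phi$, and also in $q$-degrees below $\min_\alpha n_\alpha$. For dominant $A$,
\[\ch Z(A)=\frac1{(t;q)^r_\infty}\prod_{\alpha\in\Phi^+}\frac{(q^{n_\alpha}t^{\pr{\rho}{\alpha^\vee}};q)_\infty}{(q^{n_\alpha}t^{\pr{\rho}{\alpha^\vee}+1};q)_\infty}\,.\]
\item[{\rm(b)}] $Z(A_\circ)$ is generated by $\bar S$ and the coefficients of $p(a(z))$, for $p\in\bar S^W$.
\item[{\rm(c)}] For a step as in Proposition~{\rm\ref{step}}, there are a polynomial ring $Z_*$ over $\bar S$ and an independent variable $y$ of bidegree $q^mt^{\pr{\rho}{\gamma^\vee}}$ such that
\[Z(A)=Z_*[\alpha y]\,,\qquad Z(A^+)=Z_*[y]\,.\]
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to treat dominant $A$, for which we adapt Kostant's slice \cite{kos}. Let $\g^\vee$ be the dual Lie algebra, with Cartan subalgebra identified with $\h$. Let $f$ be the sum of its negative simple root vectors. Put
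\[\mathfrak u_A:=\bigoplus_{\alpha\in\Phi^+}z^{n_\alpha}\g^\vee_{\alpha^\vee}[[z]]\,,\qquad V_A:=f+\h[[z]]+\mathfrak u_A\,.\]
The function $\alpha^\vee\mapsto n_\alpha$ is subadditive and increasing. So $\mathfrak u_A$ is a Lie algebra, and $U_A:=\exp\mathfrak u_A$ acts on $V_A$. Give a coordinate with $z$-degree $k$ and height $l$ the bidegree $q^kt^{l+1}$ on $V_A$, and $q^kt^l$ on $U_A$.

The map $\mathrm{ad}f$ is injective on $\mathfrak u_A$. If $\Sigma$ is a homogeneous complement of its image in $\h[[z]]+\mathfrak u_A$, then $U_A\times(f+\Sigma)\to V_A$ has an invertible linear part, so it is an isomorphism. Hence $Z(A):=\C[V_A]^{U_A}$ is polynomial over $\bar S$, and has the stated character. Similarly, $U_A\times(f+\h[[z]])\to V_A$ is an isomorphism after inverting $\Phi$. So restriction embeds $Z(A)$ into $Z_\infty$, and (a) follows.

For (b), take the coefficients of $z^k$, $k\ge1$, in the basic invariants. They lie in $Z(A_\circ)$ and are algebraically independent over $\bar S$. The ring they generate has the right character, because the heights of the roots form the partition dual to the exponents.

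For (c), let $y$ and $b$ be the coordinates of $z^m\g^\vee_{\alpha^\vee}$ on $\mathfrak u_A$ and on $V_A$, respectively. The subalgebra $\mathfrak u_{A^+}=\ker y$ has codimension one, so $y$ is an additive character of $U_A$. We view it as a function on $V_A\cong U_A\times(f+\Sigma)$. Then $\C[V_A]^{U_{A^+}}=Z(A)[y]$, and $V_{A^+}=\{b=0\}$.

For $u\in\mathfrak u_A$, we have $b([u,f])=0$, since $n_\beta>m$ whenever $\beta^\vee>\alpha^\vee$. So $b([u,x])=-\alpha^\vee(x)\,y(u)$ for $x\in V_A$, where $\alpha^\vee\in\bar S$. Hence $v:=b+\alpha^\vee y$ lies in $Z(A)$, and
\[Z(A^+)=Z(A)[y]/(v-\alpha^\vee y)\,.\]
As this ring is polynomial, $v$ belongs to a set of polynomial generators of $Z(A)$ over $\bar S$. Let $Z_*$ be generated by the other ones.
\end{proof}

\subsection{Reduction to type $A_1$}
For $\alpha\in\Phi$, let $G_\alpha$ be the corresponding Levi subgroup, and $\I_\alpha$, $\ii_\alpha$ its Iwahori subgroup and subalgebra. The superscript $\alpha$ refers to the objects of Section~\ref{rankone} for $G_\alpha$. To {\em localize near $\alpha$} means to invert all real affine roots outside $\pm\alpha+\Z\delta$.

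After this localization, $\I\times^{\I_\alpha}\ii_\alpha\to\ii$ is an isomorphism. So restriction to $\ii_\alpha$ is an equivalence between localized modules for $G$ and for $G_\alpha$. It takes a lattice to the lattice with the same exponents on $\pm\alpha+\Z\delta$, and it respects $Z_\infty$. An $\bar S$-free module is the intersection of its localizations near all $\alpha$.

\begin{proposition}\label{glob}
For a step $A\to A^+$, the following hold.
\begin{enumerate}
\item[{\rm(a)}] $Z(A)F^k\subset F^k$ and $yF^k\subset F^{k+1}$.
\item[{\rm(b)}] The map $y:F^0/\alpha\to F^1/F^0$ is injective, and $y:F^k/F^{k-1}\to F^{k+1}/F^k$ is bijective for $k\ge1$.
\item[{\rm(c)}] $F^1/(F^0+yF^0)\cong t^{d_1}e^{m\beta_1}L'$, by an isomorphism which is $s_\alpha$-semilinear over $Z(A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first claim that $Z(A)\subset Z^\beta_{n_\beta-1}$ near any $\beta\in\Phi$. For $A\in WA_\circ$ this is Proposition~\ref{rings}(b). A step across $H_{\alpha,m}$ adjoins $y$. If $\alpha\ne\pm\beta$, the localized ring does not change. If $\alpha=\pm\beta$, then $y\in Z_m^\beta$ because it has $q$-degree $m$. This proves the claim.

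For the given step, write $y=c\,h_m^\alpha+g$, with $c\in\bar S$ and $g\in Z_{m-1}^\alpha$. Suppose that $\alpha$ divides $c$. Then $y\in Z^\alpha_{m-1}$. Continue along a ray, and localize near $\alpha$. In $q$-degree $m$, all the later rings would lie in $Z^\alpha_{m-1}$. But they eventually contain $h_m^\alpha$, which does not lie in the localization of $Z^\alpha_{m-1}$, by Proposition~\ref{A1}(b). So $c$ is prime to $\alpha$.

Now (a) holds near every root, by Proposition~\ref{A1}(b), and hence holds globally. The sources of the maps in (b) are free over $\bar S/\alpha$. So injectivity can be checked near $\alpha$, where it is Proposition~\ref{A1}(b) again. For $k\ge1$, the source shifted by the bidegree of $y$ has the same character as the target, by \eqref{shifts}. This gives (b).

For (c), we use the isomorphism $F^1/F^0\cong t^{d_1}e^{m\beta_1}F'^0/\alpha$. By Proposition~\ref{A1}(c), it is semilinear, and near $\alpha$ it maps $yF^0$ into $\alpha F'^1/\alpha F'^0$. The quotient $L'$ is killed by $\alpha$ and has projective dimension at most $1$ over $\bar S$, so it is free over $\bar S/\alpha$. Hence the inclusion holds globally. By Proposition~\ref{step} and \eqref{shifts}, both submodules of $F^1/F^0$ have the character $q^mt^{\pr{\rho}{\gamma^\vee}}\ch(F^0/\alpha)$. So they are equal.
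\end{proof}

\begin{theorem}\label{free}
For every alcove $A$, the module $F(A)$ is free over $Z(A)$.
\end{theorem}

\begin{proof}
For a step, put $E:=F(A)/\alpha y$ and $E^+:=F(A^+)/y$. By Proposition~\ref{glob}(b), we have $E^+=F^1/yF^0$. So we have exact sequences of $Z_*$-modules
\[0\to E\to E^+\to t^{d_1}e^{m\beta_1}L'\to0\,,\qquad 0\to E^+\xrightarrow{\ \alpha\ }E\to L\to0\,.\]
Write $\tau_l(A):=\Tor_l^{Z(A)}(F(A),\C)$. Since $y$ and $\alpha y$ are not zero divisors, we have $\tau_l(A)=\Tor_l^{Z_*}(E,\C)$ and $\tau_l(A^+)=\Tor_l^{Z_*}(E^+,\C)$.

We show by induction on $N$ that $\tau_l(A)$ vanishes in weights of height at most $N$, for all $A$ and all $l\ge1$. This is clear for $N<0$. Apply the induction hypothesis to the second sequence for the reflected step. It shows that $\Tor_{l+1}(L',\C)$ vanishes in heights below $N$. Since $m\beta_1$ has positive height, the first sequence shows that $\tau_l(A)\to\tau_l(A^+)$ is injective in heights at most $N$.

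Now continue along a ray in the chamber $C\supset A$. In heights at most $N$, the modules and the rings eventually agree with $F(C)$ and $Z_\infty$. By \eqref{far}, $\tau_l$ then vanishes, which completes the induction.
\end{proof}

\section{The proof of the main theorem}

Fix a dominant weight $\lambda$, and let $A$ be the alcove containing $(1-\epsilon)\lambda+\epsilon^2\rho$ for small $\epsilon>0$. Thus $n_\alpha=\max(1,\pr{\lambda}{\alpha^\vee})$ for $\alpha\in\Phi^+$. A module is in particular a $B$-module, so it defines a sheaf on $G/B$. We call it {\em acyclic} if this sheaf has no higher cohomology.

\subsection{The character}

\begin{proposition}\label{char}
The module $e^\lambda M(A)$ is acyclic, and its character is $E_\lambda(q,t)\ch R$.
\end{proposition}

\begin{proof}
Fix $\kappa_0>0$ and a very general dominant $\bar\eta$, with $|\pr{\bar\eta}{\alpha}|<\kappa_0$ and $|\pr{\bar\eta}{\alpha^\vee}|<1$ for all $\alpha\in\Phi$. For $\mu\in\Lambda$ and $\kappa\ge\kappa_0$, the point $(\mu+\bar\eta,\kappa)$ is generic or subgeneric. Put
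\[X(\mu,\kappa):=e^\mu M(\mu+\bar\eta,\kappa)\,.\]

Let $\kappa$ be large, and let $\mu^+\in W\mu$ be dominant. By Theorem~\ref{one}(b) and Proposition~\ref{T}(b), $X(\mu,\kappa)$ is obtained from $e^{\mu^+}R$ by applying functors $\T_{i,0}$ and $\T_{i,-1}$ with $i\ne0$. Broer's theorem \cite{bro} says that $e^{\mu^+}\C[\mathfrak n]$ is acyclic. Hence so is $e^{\mu^+}R$, because $R$ is filtered by tensor products of $\C[\mathfrak n]$ with $G$-modules. By Proposition~\ref{T}(c),(f), $X(\mu,\kappa)$ is acyclic too. Its normalized character is supported on $\Pi(\mu)$, and equals $e^\mu$ if $\mu$ is dominant.

As $\kappa$ decreases, the module grows finitely many times. By Theorem~\ref{one}(c), each quotient has the form $t^dq^cX(\mu+m\alpha,\kappa)/\beta$, where $0<m<-\pr{\mu}{\alpha^\vee}$. The weight $\mu+m\alpha$ lies in $\Pi(\mu)$ and is shorter than $\mu$. By induction on the length of $\mu$, all the $X(\mu,\kappa)$ are acyclic, and their normalized characters are supported on $\Pi(\mu)$. For $\mu=\lambda$, the normalized character is $e^\lambda$ plus terms with shorter weights.

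Scaling $(\bar\eta,\kappa_0)$ down to $0$, we obtain points $\xi=\lambda+\epsilon\eta$ for which $M(\xi)$ increases to $M(A)$. So $e^\lambda M(A)$ is acyclic, and its normalized character $f$ has the form just described.

It remains to show that $f=E_\lambda$. Let $\gamma$ be a positive multiple of $\lambda$ in the coroot lattice, and let $\tau$ be the translation by $\gamma$. The inversions of $\tau$ are roots $-\alpha+k\delta$ with $\pr{\lambda}{\alpha^\vee}>0$. For small $\epsilon$ they are negative on $\xi$, with exponents $\pr{\lambda}{\alpha^\vee}-1$. So Theorem~\ref{one}(b) and Proposition~\ref{T}(b), applied along a reduced word of $\tau$, give
\[e^\lambda M(\xi)=\T_{i_1,-1}\cdots\T_{i_l,-1}\big(q^{\pr\lambda\gamma}e^\lambda M(\tau^{-1}\xi)\big)\,.\]
The lattices $M(\tau^{-1}\xi)$ also tend to $M(A)$. Indeed, $\tau^{-1}\eta$ is negative only on roots $\alpha+k\delta$ with $\pr{\lambda}{\alpha^\vee}>0$, whose exponents vanish. Therefore $\mathsf Y_\gamma f=q^{-\pr\lambda\gamma}f$. The only $\mu\in\Pi(\lambda)$ with $\pr\mu\gamma=\pr\lambda\gamma$ is $\lambda$, so $f=E_\lambda$ by Theorem~\ref{cher}.
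\end{proof}

Let $\bar F:=e^\lambda F(A)\otimes_{Z(A)}\C$. By Theorem~\ref{free}, it has a Koszul resolution by sums of shifts of $e^\lambda F(A)$, which is finite in each bidegree. So $\bar F$ is acyclic, and $\ch\bar F=E_\lambda\ch\bar R/\ch Z(A)$. We have
\[\ch\bar R=\frac{\prod_{\alpha\in\Phi^+}(1-te^{-\alpha})}{(t;q)_\infty^r\prod_{\alpha\in\Phi}(te^\alpha;q)_\infty}\,.\]
By Weyl's formula for the Euler characteristic,
\[\ch H^0(G/B,\bar F)=\frac{\sum_{w\in W}w\Big(E_\lambda\prod_{\alpha\in\Phi^+}\frac{1-te^{-\alpha}}{1-e^{-\alpha}}\Big)}{\ch Z(A)\,(t;q)_\infty^r\prod_{\alpha\in\Phi}(te^\alpha;q)_\infty}\,.\]
The numerator is a multiple of $P_\lambda$, by Theorem~\ref{cher}. Only the term $e^\lambda$ of $E_\lambda$ contributes to its leading coefficient. So this coefficient is the Poincar\'e polynomial of the stabilizer of $\lambda$, namely
\[\prod_{\alpha\in\Phi^+,\ \pr{\lambda}{\alpha^\vee}=0}\frac{1-t^{\pr{\rho}{\alpha^\vee}+1}}{1-t^{\pr{\rho}{\alpha^\vee}}}\,.\]
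Together with Proposition~\ref{rings}(a), this gives
\begin{equation}\label{final}
\ch H^0(G/B,\bar F)=H_\lambda(q,t)\,.
\end{equation}
Hence $K_{\nu\lambda}(q,t)$ has nonnegative integer coefficients. The coefficient of each power of $q$ is a polynomial in $t$, since the $\widehat T$-weight spaces of $\bar F$ are finite-dimensional.

\subsection{The sections on the arc space}
Let $C$ be the dominant chamber. The map $\widetilde\g[[z]]\to G/B$ is affine, and its fiber has the coordinate ring $F(C)$. So
\[H^0(\widetilde\g[[z]],\mathcal L_\lambda)=H^0(G/B,e^\lambda F(C))\,.\]
For a dominant alcove $A_1$, put $\widetilde F(A_1):=Z_\infty\otimes_{Z(A_1)}F(A_1)$. It is free over $Z_\infty$, and it embeds in $F(C)$ by Proposition~\ref{rings}(a). The module $e^\lambda\widetilde F(A)$ is filtered by shifts of the acyclic module $\bar F$, one for each monomial of $Z_\infty$. Therefore $H^0(G/B,e^\lambda\widetilde F(A))$ is free over $Z_\infty$, with fiber $H^0(G/B,\bar F)$. By \eqref{final}, it remains to show that $e^\lambda F(C)/\widetilde F(A)$ has no sections.

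This quotient is filtered by the modules $Q:=e^\lambda\widetilde F(A_1^+)/\widetilde F(A_1)$, where $A_1\to A_1^+$ runs over the steps along a ray, starting from $A$. Such a step crosses a hyperplane $H_{\alpha,m}$ with $\alpha\in\Phi^+$ and $m\ge\pr{\lambda}{\alpha^\vee}$. By Proposition~\ref{glob}(b), we have $F(A_1^+)=F^1[\mathsf y]/(\mathsf y-y)F^0[\mathsf y]$, where $\mathsf y$ is an indeterminate. So Proposition~\ref{glob}(c) gives
\[Q\cong t^{d_1}e^{\lambda+m\beta_1}\,Z_\infty\otimes_{Z_*}L'\,.\]
The module $Q$ is killed by $\alpha$ and has projective dimension at most $1$ over $\bar S$, so it embeds in its localization near $\alpha$. That localization is induced from $\I_\alpha$. By the transitivity of induction, it suffices to show that the corresponding module for $G_\alpha$ has no sections on $\PP^1$. By Proposition~\ref{A1}(a), it has the form $\OO_{\PP^1}(l)\boxtimes V$, where
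\[l=\pr{\lambda}{\alpha^\vee}-2m+(m-1)<0\,.\]
This completes the proof of Theorem~\ref{main}.\qed

\end{document}
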